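\documentclass[notitlepage,10pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Sph{{\mathbb S}}
\def\g{{\mathfrak g}}
\def\M{{\mathfrak M}}
\def\E{{\mathcal E}}
\def\CC{{\mathcal C}}
\def\K{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\dd{{\mathsf d}}
\def\q{{\mathbf q}}
\def\eps{\varepsilon}
\def\SL{\widetilde{\mathrm{SL}}(2,\R)}
\def\sech{\operatorname{sech}}
\def\re{\operatorname{Re}}
\def\hull{\operatorname{hull}}
\def\Proof{\noindent\textit{Proof. }}
\def\qed{$~\square$\goodbreak\medskip}

\title{Alexandrov embedded surfaces of positive genus\\ with constant mean curvature in $\SL$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For an open set of left invariant metrics on the universal cover of $\mathrm{SL}(2,\R)$ we construct closed, Alexandrov embedded surfaces with constant mean curvature and positive genus. This disproves the Alexandrov Uniqueness Conjecture of Meeks, Mira, P\'erez and Ros for homogeneous three-manifolds diffeomorphic to $\R^3$. The surfaces are close to finite unions of spheres joined by small catenoidal necks. The proof combines a rigidity estimate for configurations of tangent spheres of a resonant size, a Lyapunov-Schmidt reduction which allows necks of unrelated sizes, and a minimization argument.
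\end{abstract}

\section{Introduction and main result}

This paper deals with the following question: if $X$ is a homogeneous Riemannian three-manifold diffeomorphic to $\R^3$, must every closed, connected, Alexandrov embedded surface with constant mean curvature (CMC) in $X$ be a sphere? A closed immersed surface is called Alexandrov embedded when it is the mean convex boundary of a compact three-manifold immersed in $X$.

The affirmative answer is the Alexandrov Uniqueness Conjecture of Meeks, Mira, P\'erez and Ros, stated in the list of open problems of \cite{MP}. It is modelled on Alexandrov's theorem in Euclidean and hyperbolic space \cite{A}. The reflection method also proves it in $\mathbb H^2\times\R$ \cite{HH}, in $\mathrm{Sol}_3$ (see \cite{DM}), and more generally in the semidirect products $\R^2\rtimes_A\R$ with $A$ diagonal \cite{MP}. Most homogeneous spaces have no reflections. In them the CMC spheres have been classified \cite{MMPR}, but the conjecture has remained open. Recently Espinar and Mira \cite{EM} proved that closed, weakly stable CMC surfaces in the Heisenberg space are spheres. Liu and Ma \cite{LM} found embedded rotational CMC tori in hemispheres of some Berger spheres, against a related conjecture of Fern\'andez and Mira \cite{FM}; there the ambient space is compact. We show that uniqueness can fail in a space diffeomorphic to $\R^3$.

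We first describe the ambient spaces. On $\R^3$, with coordinates $(x,y,t)$, define for $\eps\ge0$
$$
\sigma_1+i\sigma_2=e^{-it}\big(dx+ie^{\eps x}dy\big),\qquad \sigma_3=dt+\eps e^{\eps x}dy .
$$
Then $d(\sigma_1+i\sigma_2)=-i\sigma_3\wedge(\sigma_1+i\sigma_2)$ and $d\sigma_3=\eps^2\sigma_1\wedge\sigma_2$. So this complete coframe is the left invariant coframe of a Lie group structure $G_\eps$ on $\R^3$, with identity $0$. For $\eps>0$ the group is $\SL$, while $G_0$ is the universal cover of the group of rigid motions of the plane. For $0\le\delta<\frac12$ let $X_{\delta,\eps}$ be $G_\eps$ with the metric
$$
g_{\delta,\eps}=(1+2\delta)\,\sigma_1^2+(1-2\delta)\,\sigma_2^2+\sigma_3^2 .
$$
Up to isometry and scaling, every left invariant metric on $\SL$ has this form \cite{Mi}.

\begin{Theorem}\label{T:main}
There exists $\delta_0>0$ such that for every $\bar\delta\in(0,\delta_0)$ one can find $\eps_0>0$ with the following property. If $|\delta-\bar\delta|<\eps_0$ and $0<\eps<\eps_0$, then for every $H$ in an open dense subset of some non-empty open interval $I_{\delta,\eps}\subset(0,\infty)$ the space $X_{\delta,\eps}$ contains a closed, connected, Alexandrov embedded surface with constant mean curvature $H$ and positive genus.
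\end{Theorem}

Thus the conjecture fails for an open set of metrics on $\SL$, and among these there are metrics arbitrarily close, on compact sets, to the Euclidean one. Our surfaces bound immersed handlebodies made of almost round balls joined by thin necks. Different balls may overlap, so we do not claim that the surfaces are embedded. The theorem says nothing about the Heisenberg space or the case $\delta=0$.

The proof starts from the fact that a small neck pulls together the two spheres that it joins. One therefore needs a finite family of spheres which is kept in equilibrium by cables alone. The obstruction is an \emph{expansive field}, that is, a non-trivial infinitesimal motion of all spheres under which no two tangent ones approach each other. In Euclidean space the dilation is such a field. We choose $H$ close to $2/\pi$, so that the height of a sphere slightly exceeds the period $\pi$ of the metric in $t$. At this resonance we prove that there is no expansive field other than the Killing fields. A quantitative form of this fact gives a finite configuration which cannot be contracted. We then shrink its spheres slightly, put a neck in every gap that opens, and minimize the energy with respect to the positions. No non-degeneracy of the configuration is required.

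Gluing CMC surfaces along balanced graphs goes back to Kapouleas \cite{K}, and the balancing law is the flux formula of \cite{KKS}. Our analysis of a single neck is in the spirit of Mazzeo, Pacard and Pollack \cite{MPP}. Chains and networks of small spheres in Riemannian manifolds were glued by Butscher and Mazzeo \cite{BM} and Butscher \cite{B}; there the gradient of the scalar curvature supplies an external force, which is absent here. The removal of Lagrange multipliers by means of the energy and its invariances is a standard device, see \cite{PX} and, for closed chains of spheres with prescribed mean curvature, \cite{CM}. The duality between equilibria and expansive motions comes from the theory of tensegrities \cite{RW,CDR}. The reduction to an eigenvector of a solvable group acting on a cone is due to Furstenberg \cite{F}.

Section \ref{S:spheres} describes the spheres. In Section \ref{S:contacts} we introduce expansive fields and study them for $\eps=0$, and in Section \ref{S:rigidity} we prove the rigidity estimate. The finite configuration is found in Section \ref{S:locked}. Section \ref{S:reduction} contains the reduction, and Section \ref{S:variational} the end of the proof.

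\section{Preliminaries on spheres}\label{S:spheres}

From now on $\delta,\eps\ge0$ are small and $G=G_\eps$. The group law depends smoothly on $\eps$. We write $w=(x,y)\simeq x+iy$, we denote by $J$ the rotation of the plane by $\pi/2$, and we put $R_t=e^{tJ}$. For $\eps=0$ the product is $(w,t)(w',t')=(w+R_tw',t+t')$, and $X_{0,0}$ is Euclidean space.

Let $\g$ be the space of right invariant vector fields, that is, of fields which preserve $\sigma_1,\sigma_2,\sigma_3$. They are Killing fields, and each is determined by its value at one point. For $\eps>0$ a basis is
\begin{equation}\label{eq:K}
K_1=\partial_y,\qquad K_2=\partial_x-\eps y\,\partial_y,\qquad
K_3=-y\,\partial_x+\frac{\eps^2y^2-e^{-2\eps x}}{2\eps}\,\partial_y+e^{-\eps x}\partial_t ,
\end{equation}
with $[K_2,K_1]=\eps K_1$, $[K_2,K_3]=-\eps K_3$, $[K_1,K_3]=-K_2$. For $\eps=0$ one replaces $K_3$ by $(Jw,1)$.

The map $\zeta(w,t)=(w,t+\pi)$ is the right translation by $(0,\pi)$, so it fixes every element of $\g$. It is an isometry, since it only changes the signs of $\sigma_1,\sigma_2$. Hence $\iota(q)=(0,-\pi)\,\zeta(q)$ is an isometric automorphism. It fixes the $t$-axis and acts as $-1$ on $\ker\sigma_3$ along it.

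We denote by $\M$ the mean curvature with respect to the inner unit normal $N$. Given $H$, we set $\E=\mathrm{Area}-2H\,\mathrm{Vol}$, where $\mathrm{Vol}$ is the integral of a fixed primitive of the volume form. If a closed surface moves with velocity $\xi$, the derivative of $\E$ is
\begin{equation}\label{eq:first}
2\int(H-\M)\langle\xi,N\rangle .
\end{equation}

\begin{Lemma}\label{L:spheres}
For $\ell\in[2,4]$ there is an embedded, $\iota$-invariant sphere $S_\ell\subset X_{\delta,\eps}$ with mean curvature $2/\ell$, which depends smoothly on $(\delta,\eps,\ell)$ and equals $\{|q|=\ell/2\}$ for $\delta=\eps=0$. The map $Z\mapsto\langle Z,N\rangle$ is an isomorphism of $\g$ onto the kernel of its Jacobi operator.
\end{Lemma}

\Proof
In normal coordinates of $g_{0,\eps}$ at $0$, where $\iota$ is linear, consider radial graphs $\frac\ell2(1+f)$ over $\Sph^2$, with $f$ orthogonal to the linear functions. For $\delta=\eps=0$ and $f=0$, the functions $\langle Z,N\rangle$ are the linear ones, and they form the kernel of $\Delta_{\Sph^2}+2$. So the implicit function theorem gives a unique small solution $(f,Z)$ of $\M=2/\ell+\langle Z,N\rangle$. By uniqueness the graph is $\iota$-invariant. Since $\E$ is invariant under the flow of $Z$, (\ref{eq:first}) gives $Z=0$. The kernel of the Jacobi operator contains the functions $\langle Z,N\rangle$, and has dimension at most three by continuity.
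\qed

For $c\in G$ with $\frac52<|c|<\frac72$, the convex surfaces $S_\ell$ and $cS_\ell$ are externally tangent for exactly one value $\ell=\Phi(c)$. The function $\Phi$ is smooth in $(c,\delta,\eps)$, equals $|c|$ for $\delta=\eps=0$, and satisfies $\Phi(c^{-1})=\Phi(\iota c)=\Phi(c)$. Its level sets near $|c|=\pi$ are strictly convex. On each of them the point of tangency is a map $C^1$-close to $c/2$, so it determines $c$. For $\eps=0$ the symmetries read
\begin{equation}\label{eq:sym}
\Phi(w,t)=\Phi(-w,t)=\Phi(R_{-t}w,-t).
\end{equation}
Let $\CC_0$ be the level set of $\Phi$ through $(0,\pi)$ for $\eps=0$. Near that point it has the equation
$$
t=\pi-\tfrac12\langle Qw,w\rangle+O(|w|^4)
$$
with $Q=Q(\delta)$ positive definite. Let $\Gamma=\CC_0\cap\{t=0\}$.

\begin{Lemma}\label{L:shape}
There is $\delta_0>0$ such that, for $0<\delta<\delta_0$, the matrix $Q$ is not scalar, and neither $|w|$ nor $\langle Qw,w\rangle$ is constant on $\Gamma$.
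\end{Lemma}

\Proof
Let $\eps=0$ and $\ell=\pi$. Divide the coordinates by $\pi/2$ and call them $(w,z)$. The metric becomes a multiple of $|dw|^2+dz^2+\delta k$, where $k=2\re(e^{-i\pi z}dw^2)$ has zero trace and divergence. Let $\nu$ be the radial unit field. To first order in $\delta$ the volume form is unchanged, and the outer normal of the concentric spheres changes by $-k\nu+\frac12k(\nu,\nu)\nu$. On $\Sph^2$ the divergence of this field is
$$
2k(\nu,\nu)+\tfrac12\partial_\nu\big(k(\nu,\nu)\big)=\re\big[(4-i\pi z)e^{-i\pi z}w^2\big].
$$
Hence $S_\pi$ is the radial graph of $1+\delta f+O(\delta^2)$, where $(\Delta_{\Sph^2}+2)f$ equals this function. It follows that $f=\re(w^2F(z))$, with $F$ smooth on $[-1,1]$, $F(-z)=\overline{F(z)}$, and
$$
(1-z^2)F''-6zF'-4F=(4-i\pi z)e^{-i\pi z}.
$$
Integrating once, the even function $F_1=\re F$ satisfies $(1-z^2)F_1'-4zF_1=z\cos\pi z+\frac3\pi\sin\pi z$. We evaluate this at $z=1$, and we also integrate it against $1-z^2$. This gives
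$$
F_1(1)=\frac14,\qquad F_1(0)=-\int_0^1(1-z^2)\Big(z\cos\pi z+\frac3\pi\sin\pi z\Big)dz=-\frac4{\pi^2}.
$$
For $\delta=0$ and $c=\pi(w,z)$, $(w,z)\in\Sph^2$, the point of tangency has direction $(w,z)$ on $S_\pi$, and it is the translate by $c$ of the point with direction $(-e^{-i\pi z}w,-z)$. Therefore $\CC_0$ is the radial graph of
$$
\pi+\frac{\pi\delta}2\re\Big(w^2\big[F(z)+e^{-2\pi iz}F(-z)\big]\Big)+O(\delta^2),
$$
with remainder in $C^2$. So $Q=\frac1\pi\operatorname{diag}(1-\frac\delta2,1+\frac\delta2)+O(\delta^2)$. In polar coordinates the level curves of $Q$ are proportional to $1+\frac\delta4\cos2\theta+O(\delta^2)$, whereas $\Gamma$ is proportional to $1-\frac{4\delta}{\pi^2}\cos2\theta+O(\delta^2)$.
\qed

\section{Contacts and expansive fields}\label{S:contacts}

Set $\dd(q,q')=\Phi(q^{-1}q')$. This function is symmetric, and invariant under left translations and under $\zeta$. We introduce a third small parameter $\eta$ and put
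\begin{equation}\label{eq:ell}
\ell=\Phi(0,\pi+\eta),\qquad \CC=\{\Phi=\ell\}.
\end{equation}
A \emph{contact} is a pair $(q,q')$ with $\dd(q,q')=\ell$, which means that $qS_\ell$ and $q'S_\ell$ are tangent. The \emph{strain} of a vector field $Y\in L^\infty_{loc}$ is the function on contacts
$$
e_Y(q,q')=\partial_q\dd\cdot Y(q)+\partial_{q'}\dd\cdot Y(q').
$$
It vanishes for $Y\in\g$. We say that $Y$ is \emph{expansive} if $e_Y\ge0$ almost everywhere. For $\Omega$ open, $\|Y\|_\Omega$ is the norm in $L^\infty(\Omega)$, and $[Y]_\Omega$ is the essential supremum of the negative part of $e_Y$ over the contacts in $\Omega\times\Omega$.

\begin{Remark}\label{R:ae}
Let $q\mapsto q'(q)$ be a local diffeomorphism whose graph consists of contacts in $\Omega\times\Omega$. Then $e_Y(q,q'(q))\ge-[Y]_\Omega$ for almost every $q$. Indeed, locally the graph is a leaf of a foliation of the set of contacts by such graphs. The inequality holds on almost every leaf, and $Y\circ q'$ depends continuously on the leaf in $L^1_{loc}$. We use this without further mention.
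\end{Remark}

A point $q$ is \emph{held} by an open set $\Omega$ if the only vector $\xi$ with $\partial_q\dd(q,q')\cdot\xi\ge0$ for all contacts $(q,q')$, $q'\in\Omega$, is $\xi=0$. Equivalently, finitely many of these covectors, say those with $q'=qc_1,\dots,qc_k$, span positively. This condition is open in $q$ and in $(\delta,\eps,\eta)$, and it gives
\begin{equation}\label{eq:held}
|Y(\tilde q)|\le C\max_{i}\Big(|Y(\tilde qc_i)|+e_Y(\tilde q,\tilde qc_i)_-\Big)\quad\text{for $\tilde q$ near $q$.}
\end{equation}
Let $\Omega^{(0)}=\Omega$, and let $\Omega^{(k+1)}$ consist of $\Omega^{(k)}$ and the points held by it. The open set $\hull\Omega=\bigcup_k\Omega^{(k)}$ contains all the points that it holds.

We need some formulas for the strain. Write $Y=u\,\partial_x+v\,\partial_y+h\,\partial_t=(V,h)$. From now on a prime denotes the value at $q'$ and a dot the derivative in $t$. The vector $\Delta=(x'-x,\,e^{\eps x}(y'-y))$ is invariant under the flows of $K_1$ and $K_2$. So the almost vertical contacts are given by
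\begin{equation}\label{eq:psi}
t'=t+\pi+\psi(t,\Delta),\qquad
\psi=\eta-\eps\Delta_2-\tfrac12\langle Q_t\Delta,\Delta\rangle+O\big((\eps+|\eta|+|\Delta|)|\Delta|^2\big),
\end{equation}
where $Q_t=R_tQR_{-t}$, and $\psi$ is smooth and $\pi$-periodic in $t$. The linear term is exact, because $\iota$-invariance makes $\CC$ tangent to $\ker\sigma_3$ at $(0,\pi+\eta)$. At such a contact, with $q=(0,t)$, the strain is a positive multiple of
\begin{equation}\label{eq:top}
h'-(1+\psi_t)h-\big\langle\psi_\Delta,\;V'-V+\eps u\Delta_2\mathbf e_2\big\rangle .
\end{equation}

\emph{In the rest of this section $\eps=\eta=0$ and $0<\delta<\delta_0$.} With $p=R_t\Phi_w$ and $m=\Phi_t$, evaluated at $(R_{-t}\Delta,t'-t)$, we have
\begin{equation}\label{eq:strain0}
e_Y=\langle p,V'-V-hJ\Delta\rangle+m(h'-h).
\end{equation}
By (\ref{eq:sym}), contacts come in pairs $(\pm\Delta,\pm p,m)$. For horizontal contacts, those with $t'=t$, (\ref{eq:sym}) also gives $2m=-\langle p,J\Delta\rangle$, and so
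\begin{equation}\label{eq:hor}
e_Y=\langle p,V'-V\rangle+m(h+h').
\end{equation}
Given a unit vector $n\in\R^2$, let $(\Delta_0(t),p_0(t),m_0(t))$ be the horizontal contact with $\Delta_0\in\R_+Jn$. As $t$ varies, $R_{-t}\Delta_0$ runs over $\Gamma$. By Lemma \ref{L:shape} there are open intervals $I_+,I_-,I_0$ such that
\begin{equation}\label{eq:intervals}
\pm m_0>0\ \text{ on } I_\pm,\qquad p_0\text{ and }Q_t\Delta_0\text{ are linearly independent on }I_0 .
\end{equation}

\begin{Lemma}\label{L:slabs}
For every non-empty open interval $I$, each point is held by $\{t\in I+\pi\Z\}$.
\end{Lemma}

\Proof
Given $q=(w,t)$, choose $s_0\in(0,\pi)$ with $t+s_0\in I+\pi\Z$, and let $s$ be $s_0$ or $s_0-\pi$. Take a point $(w_1,s)$ of $\CC_0\cap\{t=s\}$ nearest to the axis. For the corresponding contact $\langle p,J\Delta\rangle=0$. By (\ref{eq:sym}) the point $(w_1,-s)$ lies in the strictly convex body bounded by $\CC_0$, so $ms>0$. Let $\xi=(V,h)$ be as in the definition of held point. Then (\ref{eq:strain0}) gives $mh\le-|\langle p,V\rangle|$ for both values of $s$, and so $h=0$. The remaining contacts at height $s$ give $V=0$.
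\qed

\begin{Lemma}\label{L:half}
The hull of every open affine half-space contains the boundary plane.
\end{Lemma}

\Proof
If the plane is horizontal, the inequalities for $\xi=(V,h)$ at one of its points extend by continuity to all horizontal contacts. By (\ref{eq:hor}) they give $mh\ge|\langle p,V\rangle|$. Since $m$ takes both signs, $\xi=0$.

Otherwise the half-space is $\{\langle n,w\rangle+bt<b_0\}$ with $|n|=1$. By invariance under horizontal translations and $\zeta$, its hull is a set $\Omega=\{\langle n,w\rangle<a(t)\}$. The function $a\ge b_0-bt$ is lower semicontinuous, possibly infinite, and $a(t+\pi)=a(t)-b\pi$. Let $I$ be $I_+$ if $b<0$, $I_-$ if $b>0$, and $I_0$ if $b=0$. By Lemma \ref{L:slabs} it suffices to prove that $a=\infty$ on $I$.

Suppose not, and minimize the sum of $a$ and a smooth function which tends to $\infty$ at the ends of $I$. We get $t_0\in I$ with $a(t_0)<\infty$ and $a(t)\ge a(t_0)-C|t-t_0|$ near $t_0$. The point $q=(a(t_0)n,t_0)$ is not in $\Omega$, so it is not held by $\Omega$. Let $(V,h)\neq0$ be a vector which shows this. The horizontal contacts with $\langle n,\Delta\rangle<0$ end in $\Omega$. Letting $\Delta\to\pm\Delta_0$ we obtain
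\begin{equation}\label{eq:m0}
m_0h\ge|\langle p_0,V\rangle| .
\end{equation}
If $b<0$, all the contacts $(q,q')$ with $q'$ near $\zeta q$ end in $\Omega$. By (\ref{eq:top}), $-(1+\psi_t)h+\langle\psi_\Delta,V\rangle\ge0$ for small $\Delta$. With (\ref{eq:m0}) this gives first $h=0$ and then $V=0$. If $b>0$ we use the contacts near $\zeta^{-1}q$ in the same way.

Let $b=0$. The contacts near $\zeta^{\pm1}q$ have $t'-t_0=\pm\pi+O(|\Delta|^2)$. So they end in $\Omega$ when $\Delta\to0$ along a ray on which $\langle n,\Delta\rangle<0$. They give $h=0$, and then $\langle Q_{t_0}\Delta,V\rangle\le0$ on these rays. Thus $V$ is orthogonal to $Q_{t_0}\Delta_0$, and to $p_0$ by (\ref{eq:m0}). So $V=0$. In all cases we have a contradiction.
\qed

The main result of this section describes the expansive fields with an exponential behaviour.

\begin{Theorem}\label{T:limit}
Let $Y\notin\g$ be expansive. Assume that $\partial_xY-\lambda_1Y$, $\partial_yY-\lambda_2Y$ and $\zeta^*Y-e^\beta Y$ belong to $\g$, for some $\lambda\in\R^2$ and $\beta\in\R$. Then $\lambda=0$, $\beta=0$ and $Y=(Mw+V(t),h(t))$, where $h$ is $\pi$-periodic and $M$ is a constant matrix with $M+M^T$ positive definite.
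\end{Theorem}

\Proof
All expansions in $\Delta$ below are made after integrating against a non-negative test function of $t$ and changing variables, so they need no regularity in $t$.
\medskip

\noindent\textbf{Case 1.} $(\lambda,\beta)\neq0$. The commuting operators $\partial_x,\partial_y,\zeta^*-1$ are nilpotent on $\g$. So one of the three operators in the statement is invertible on $\g$. After adding an element of $\g$ to $Y$, that operator annihilates $Y$, and by commutation so do the others. Thus $Y=e^{\langle\lambda,w\rangle}(V(t),h(t))$ and $\zeta^*Y=e^\beta Y$. Choose $n$ with $\lambda\in\R n$.

Let $\beta\neq0$. Formula (\ref{eq:top}) with $\Delta=0$ gives $\beta h\ge0$, and (\ref{eq:hor}) with $\Delta=\Delta_0$ gives $m_0h\ge0$. Hence $h=0$ on one of the intervals $I_\pm$. There the linear term of (\ref{eq:top}) is $(e^\beta-1)\langle Q_t\Delta,V\rangle$, and so $V=0$ as well.

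Let $\beta=0$. The linear term of (\ref{eq:top}) is $\langle\lambda,\Delta\rangle h$, so $h=0$. The quadratic term is then $\langle\lambda,\Delta\rangle\langle Q_t\Delta,V\rangle$, and (\ref{eq:hor}) is $(e^{\langle\lambda,\Delta\rangle}-1)\langle p,V\rangle$. Both are non-negative, and $\langle\lambda,\Delta\rangle$ changes sign at $\Delta_0$. So $V$ is orthogonal to $Q_t\Delta_0$ and $p_0$, and it vanishes on $I_0$.

In both situations Lemma \ref{L:slabs} and (\ref{eq:held}) give $Y=0$, which is excluded.
\medskip

\noindent\textbf{Case 2.} $(\lambda,\beta)=0$. The equality of mixed derivatives shows that the fields $\partial_xY,\partial_yY\in\g$ have no component along $(Jw,1)$. So $Y=(Mw+V(t),h(t))$, and after adding a multiple of $(Jw,1)$ we may take $M$ symmetric. The field $\zeta^*Y-Y\in\g$ does not depend on $w$. Hence $h$ is periodic and $V(t+\pi)-V(t)$ is a constant, which vanishes by the linear term of (\ref{eq:top}). The quadratic term says that $Q_tM+MQ_t+h\dot Q_t-\dot hQ_t$ is a positive semidefinite matrix-valued measure. Multiplying on both sides by $P=Q_t^{-1}$, the same holds for
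$$
MP+PM-\tfrac{d}{dt}(hP).
$$
Its integral over a period is $\pi(\operatorname{tr}P)M$, so $M\ge0$.

Suppose that $M\xi=0$ for a unit vector $\xi$. Then $M=\mu\,J\xi\otimes J\xi$ and the measure annihilates $\xi$. This means that $h\langle P\xi,\xi\rangle$ is constant and
$$
\tfrac{d}{dt}\big(h\langle P\xi,J\xi\rangle\big)=\mu\langle P\xi,J\xi\rangle .
$$
Since $Q$ is not scalar, $\langle P\xi,J\xi\rangle$ has a simple zero. There $h$ vanishes. Hence $h\equiv0$ and $\mu=0$. Now the paired contacts in (\ref{eq:strain0}) give $\langle p,V(t')-V(t)\rangle=0$ almost everywhere. So $V$ is constant and $Y\in\g$, a contradiction.
\qed

\section{The rigidity estimate}\label{S:rigidity}

Fix $\bar\delta\in(0,\delta_0)$. In this section we prove:

\begin{Theorem}\label{T:rigid}
There is $\eps_0>0$ with the following property. If
\begin{equation}\label{eq:window}
|\delta-\bar\delta|<\eps_0,\qquad 0<\eps<\eps_0,\qquad \eps^{3/2}\le\eta\le2\eps^{3/2},
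\end{equation}
then every expansive field belongs to $\g$. Moreover there are a non-empty bounded open set $\Omega$ and a constant $C$, depending on $(\delta,\eps,\eta)$, such that
\begin{equation}\label{eq:rigid}
\inf_{Z\in\g}\|Y-Z\|_\Omega\le C\,[Y]_\Omega\qquad\text{for all }Y\in L^\infty(\Omega).
\end{equation}
\end{Theorem}

Four lemmas prepare the proof. In all of them $(\delta,\eps,\eta)$ lies in a small neighbourhood of $(\bar\delta,0,0)$.

\begin{Lemma}\label{L:harnack}
There is a fixed ball $U$ with the following property. Given the parameters, every bounded set lies in a bounded open set $\Omega\supset U$ such that
\begin{equation}\label{eq:harnack}
\|Y\|_\Omega\le C\big(\|Y\|_U+[Y]_\Omega\big)\quad\text{for all }Y .
\end{equation}
The same $\Omega$ and $C$ work for nearby parameters.
\end{Lemma}

\Proof
Take first the parameters $(\bar\delta,0,0)$. By Lemma \ref{L:half}, a point $q$ on the boundary of a half-space with outer normal $\nu$ lies in the hull of a relatively compact open subset of that half-space. This subset is contained in every large ball whose boundary passes close to $q$ with outer normal close to $\nu$. Modulo horizontal translations and $\zeta$, the pairs $(q,\nu)$ form a compact set. So a large ball $U$ satisfies $\overline U\subset\hull U$. By compactness and openness this inclusion persists for nearby parameters. The set $\{c:cU\subset\hull U\}$ is then a neighbourhood of the identity, and it is closed under products because $c\hull U=\hull(cU)$. Therefore $\hull U=G$.

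A given bounded set lies in an open set $\Omega_k\Subset U^{(k)}$ for some $k$. By downward induction choose open sets $\Omega_j\Subset U^{(j)}$ such that each point of $\overline{\Omega_{j+1}}$ lies in $\Omega_j$ or is held by it. Put $\Omega=U\cup\bigcup_j\Omega_j$. By (\ref{eq:held}), $\|Y\|_{\Omega_{j+1}}\le C(\|Y\|_{\Omega_j}+[Y]_\Omega)$, also for nearby parameters.
\qed

We call $Y$ \emph{normalized} if it is orthogonal to $\g$ in $L^2(U)$ and $\|Y\|_U=1$. Weak convergence will mean weak-$*$ convergence in $L^\infty_{loc}$.

\begin{Lemma}\label{L:compact}
Consider a convergent sequence of parameters, and normalized fields $Y_n$ with $[Y_n]_\Omega\to0$ for every bounded $\Omega$. Then a subsequence converges weakly to an expansive field which is not in $\g$.
\end{Lemma}

\Proof
By Lemma \ref{L:harnack} a weak limit exists. It is expansive and orthogonal to $\g$, so we only have to show that it is not zero. Using the components $\sigma_i(Y)$, write
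$$
e_Y(q,qc)=\langle a(c),Y(qc)\rangle-\langle b(c),Y(q)\rangle,\qquad c\in\CC .
$$
Here $a(c)\ne0$, and $b(c)$ is $C^1$-close to $c/|c|$. Hence each vector $\xi$ can be written as $\int_\CC\varphi(c)b(c)\,dc$, and $a(c)=\int_\CC\varphi_1(c,c')b(c')\,dc'$, with smooth densities $\varphi,\varphi_1\ge0$ which depend continuously on the parameters. We can take $\varphi_1$ supported where $b(c')$ is not parallel to $a(c)$. Applying the strain inequality twice, for almost every $q\in U$ we get
$$
\langle\xi,Y_n(q)\rangle\le\iint\varphi(c)\varphi_1(c,c')\langle a(c'),Y_n(qcc')\rangle\,dc\,dc'+o(1).
$$
On the support of $\varphi_1$ the map $(c,c')\mapsto cc'$ is a submersion, because the image of its differential is a translate of $a(c)^\perp+b(c')^\perp$. So the double integral equals $\int\langle k_n(c),Y_n(qc)\rangle\,dc$, an integral over $G$ with smooth, compactly supported, convergent kernels $k_n$. If $Y_n\to0$ weakly, it tends to $0$ uniformly on $U$. Taking $\xi=\pm\mathbf e_i$ we get $\|Y_n\|_U\to0$, which is false.
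\qed

\begin{Lemma}\label{L:zero}
If $e_Y=0$ almost everywhere, then $Y\in\g$.
\end{Lemma}

\Proof
By Lemma \ref{L:compact} it is enough to treat the parameters $(\bar\delta,0,0)$. Let $\mathcal Z$ be the space of fields with zero strain. By the same lemma, a weakly null sequence in $\mathcal Z$, orthogonal to $\g$, tends to zero in the norm $\|\cdot\|_U$. So $\mathcal Z/\g$ has a compact unit ball, and $\mathcal Z$ is finite-dimensional. Being invariant under left translations, it consists of smooth fields.

If $\mathcal Z\neq\g$, then $\partial_x,\partial_y,\zeta^*$ have a common complex eigenvector $Y$ modulo $\g$, with eigenvalues $\lambda_1,\lambda_2,\mu$. If $\lambda=0$ and $\mu=1$, we apply Theorem \ref{T:limit} to $\pm\re Y$ and $\pm\operatorname{Im}Y$, and we find that these fields are in $\g$. Otherwise, as in Case 1 above, we may assume that $Y=e^{\langle\lambda,w\rangle}(V(t),h(t))$ and $\zeta^*Y=\mu Y$. The terms of order zero and one in (\ref{eq:top}) give $(\mu-1)h=0$ and $\mu h\lambda+(\mu-1)Q_tV=0$. For $\mu\ne1$ this gives $Y=0$. For $\mu=1$ it gives $h=0$, and the quadratic term $\langle\lambda,\Delta\rangle\langle Q_t\Delta,V\rangle=0$ gives $V=0$. Each case is contradictory.
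\qed

\begin{Lemma}\label{L:eigen}
Let $\eps>0$. If there is an expansive field which is not in $\g$, then there is one which satisfies
\begin{equation}\label{eq:eigen}
[K_1,Y]=\kappa K_3,\qquad [K_2,Y]=\lambda Y+b_1K_1,\qquad \zeta^*Y=e^\beta Y+b_2K_1
\end{equation}
with real constants. Moreover, either {\rm(A)} $\kappa=0$, or {\rm(B)} $\lambda=-2\eps$ and $\beta=b_2=0$.
\end{Lemma}

\Proof
Let $\mathcal Y$ be the cone of expansive fields modulo $\g$, with the topology of distributions. Put $\Lambda(Y)=\int_{|q|<R}\int_\CC e_Y(q,qc)\,dc\,dq$. For $R$ large, $\Lambda\ge1/R$ on normalized expansive fields, since otherwise Lemma \ref{L:compact} would produce a field which contradicts Lemma \ref{L:zero}. By Lemma \ref{L:harnack}, $\{\Lambda=1\}$ is then a compact convex base of $\mathcal Y$.

A commuting family of continuous linear automorphisms of such a cone has a common eigenvector in it. Indeed, the Schauder-Tychonoff theorem gives an eigenvector of one of them, and the eigenvectors with the same eigenvalue form a closed convex subcone which is invariant under the others. One concludes by induction and compactness.

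Apply this to the flow of $K_1$. We get $Y\in\mathcal Y\setminus\{0\}$ with $[K_1,Y]=\nu Y$ modulo $\g$. The possible values of $\nu$ are bounded, by compactness of the base. Since the flow of $K_2$ multiplies $\nu$ by arbitrary positive factors, $\nu=0$. So the subcone $\{[K_1,Y]\in\g\}$ is not trivial. It is invariant under the flow of $K_2$ and under $\zeta$, which commute. Let $Y$ be a common eigenvector in it:
$$
[K_2,Y]=\lambda Y+Z_1,\qquad \zeta^*Y=e^\beta Y+Z_2,\qquad Z_1,Z_2\in\g .
$$
As $[K_1,\g]=\mathrm{span}\{K_1,K_2\}$, we can choose the representative so that $[K_1,Y]=\kappa K_3$. Taking the bracket of the two relations with $K_1$ gives $-\kappa(\lambda+2\eps)K_3=[K_1,Z_1]$ and $\kappa(1-e^\beta)K_3=[K_1,Z_2]$. All four sides must vanish, and this proves (\ref{eq:eigen}). If $\kappa\neq0$, then $\lambda=-2\eps$ and $\beta=0$. Since $\zeta^*$ commutes with $[K_2,\cdot]$, we then get $(\lambda-\eps)b_2=0$, so $b_2=0$.
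\qed

\noindent\emph{Proof of Theorem \ref{T:rigid}.}
Suppose that the first assertion fails along a sequence $\delta\to\bar\delta$, $\eps\to0$, with $\eta$ as in (\ref{eq:window}). Let $Y=(u,v,h)$ be given by Lemma \ref{L:eigen}. We omit the index of the sequence and pass to subsequences freely. In particular the same alternative, (A) or (B), holds throughout.
\medskip

\noindent\textbf{Step 1.} \emph{Bounds on $Y$.} Scale $Y$ so that it differs from a normalized field $\widetilde Y$ by an element of $\g$. By Lemma \ref{L:harnack} the fields $\widetilde Y$ are locally bounded, and hence $\lambda$ and $\beta$ are bounded. By Lemma \ref{L:compact} and Theorem \ref{T:limit}, $\lambda,\beta\to0$ and $\widetilde Y$ converges weakly to a field $(Mw+V_\infty(t),h_\infty(t))$ with $M_{11},M_{22}>0$ and $h_\infty$ periodic. The fields $[K_1,\widetilde Y]$ and $[K_2,\widetilde Y]-\lambda\widetilde Y$ belong to $\g$ and converge as distributions, hence smoothly. So the derivatives of $\widetilde Y$ in $x,y$ are locally bounded, and their traces on the $t$-axis converge weakly.

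From now on functions of $t$ alone are traces on this axis. Consider
$$
B(t)=\begin{pmatrix}u_x&u_y+h\\ v_x-h&v_y+\eps u\end{pmatrix}
=\begin{pmatrix}\lambda u&h\\ v_x-h&\eps u-\kappa/(2\eps)\end{pmatrix},
$$
where the second equality follows from (\ref{eq:eigen}). The first matrix vanishes for the fields (\ref{eq:K}), so it can be computed from $\widetilde Y$. Thus $B$ is locally bounded and converges weakly to $B_0=M-h_\infty J$. In particular $h$ converges weakly to the periodic function $h_0=(B_0)_{12}$.

In case (A), $\eps u\to M_{22}$ weakly and $\lambda/\eps\to M_{11}/M_{22}$. In case (B), $\kappa/\eps=-B_{11}-2B_{22}$. Since $\nabla h=(h_x,h_y)=(\lambda h,\kappa)$, the functions $\nabla h/\eps$ converge weakly to
\begin{equation}\label{eq:gamma}
\gamma=\Big(\frac{M_{11}}{M_{22}}h_0,\ 0\Big)\ \text{ in case (A)},\qquad \gamma=(-2h_0,\ -M_{11}-2M_{22})\ \text{ in case (B)}.
\end{equation}
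In both cases $\lambda,\kappa=O(\eps)$, and $\eps u,h,v_x$ are locally bounded. Now $\partial_yY=\kappa K_3$, and on $\{y=0\}$ we have $u_x=\lambda u$, $h_x=\lambda h$, $v_{xx}=(\lambda-\eps)v_x$. So the second derivatives in $x,y$ are locally $O(\eps)$ for $V$ and $O(\eps^2)$ for $h$. Finally let $\overline V$ be the mean of $V$ over $0<t<\pi$. The difference $V-\overline V$ is locally bounded, because the components of the fields (\ref{eq:K}) do not depend on $t$. We set
$$
W=(e^\beta-1)\overline V+b_2\mathbf e_2,\qquad \mu=\eps^2+|\beta|+\eps|W| .
$$

\noindent\textbf{Step 2.} \emph{Expansion of the strain.} Let $D(t)$ be a smooth $\pi$-periodic plane vector, and use (\ref{eq:top}) with $\Delta=\eps D(t)$. We may do so on the axis because $Y$ is continuous in $x,y$. By (\ref{eq:psi}), $t'=T+\pi$ with $T=t+\eta+\eps^2\widehat\psi(t)$, where $\widehat\psi$ converges smoothly, and
$$
-\psi_\Delta=\eps\big(Q_tD+\mathbf e_2+o(1)\big),\qquad \psi_t=\eps^2\big(\langle Q_tD,JD\rangle+o(1)\big)
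$$
in $C^1$. By (\ref{eq:eigen}) and Step 1,
\begin{align*}
h'&=h(T)+(e^\beta-1)h(T)+\eps e^\beta\langle\nabla h(T),D\rangle+O(\eps^4),\\
V'&=V(T)+W+\eps e^\beta\nabla V(T)D+O(|\beta|+\eps^3).
\end{align*}
We integrate (\ref{eq:top}) against a test function $\varphi\ge0$, and we change variables in the terms which contain $T$. The difference $V(T)-V(t)$ contributes $O(\eps\eta)=o(\eps^2)$. The difference $h(T)-h(t)$ contributes $-\int h\,\frac d{dt}\big((T-t)\varphi\big)+O(\eta^2)$. In the other terms, replacing $T$ by $t$ costs $o(\mu)$. Since $\nabla VD+\eps uD_2\mathbf e_2=(B+hJ)D$, the two terms containing $\langle Q_tD,JD\rangle$ cancel. We arrive at
\begin{multline}\label{eq:expansion}
\int\varphi\Big[\beta h+\eps\langle\nabla h,D\rangle+\eps^2hD_1+\eps\langle Q_tD+\mathbf e_2,\,W+\eps BD\rangle\Big]dt\\
-\int h\Big[\eta\dot\varphi+\eps^2\tfrac d{dt}(\widehat\psi\varphi)\Big]dt\ \ge\ o(\mu).
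\end{multline}

\noindent\textbf{Step 3.} \emph{The limit inequality.} Fix $\varphi_0\ge0$ with $\sum_k\varphi_0(t+k\pi)=1$. Since $h(t+\pi)=e^\beta h(t)$, we have $\eta\int h\dot\varphi_0=O(\eta\beta)=o(\mu)$.

We claim that $\mu=O(\eps^2)$. In case (B), $\beta=W=0$. In case (A), $\eps W_1=(M_{22}+o(1))\beta$. If $\mu/\eps^2\to\infty$, then $\eps W/\mu$ has a limit $W_*\neq0$. Dividing (\ref{eq:expansion}) by $\mu$, with $\varphi=\varphi_0$, we find that $\int_0^\pi\langle Q_tD,W_*\rangle\,dt$ is bounded below independently of $D$. This is absurd.

So $\beta/\eps^2\to\beta_0$ and $W/\eps\to W_0$. In case (A) we have $\langle W_0,\mathbf e_1\rangle=M_{22}\beta_0$, and in case (B) $\beta_0=W_0=0$.

Next divide (\ref{eq:expansion}) by $\eta\gg\eps^2$. We get $\int h_0\dot\varphi\le0$ for every $\varphi\ge0$. Being monotone and periodic, $h_0$ is constant, and then $B_0$ and $\gamma$ are constant too. Finally take $\varphi=\varphi_0$, divide by $\eps^2$, and put $\xi=Q_tD$. For every smooth periodic $\xi(t)$ we obtain $\int_0^\pi\Theta(t,\xi(t))\,dt\ge0$, where
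$$
\Theta(t,\xi)=\beta_0h_0+\langle W_0,\xi+\mathbf e_2\rangle+\big\langle\gamma+h_0\mathbf e_1+B_0^T(\xi+\mathbf e_2),\ Q_t^{-1}\xi\big\rangle .
$$
Consequently, if $\int_0^\pi\Theta(t,\xi_*)\,dt=0$ for a constant $\xi_*$, then $\nabla_\xi\Theta(t,\xi_*)=0$ for every $t$.
\medskip

\noindent\textbf{Step 4.} \emph{The contradiction.} In case (B), $\Theta(t,0)=0$. Hence $\gamma+h_0\mathbf e_1+B_0^T\mathbf e_2=0$. But by (\ref{eq:gamma}) the second component of this vector is $-M_{11}-M_{22}<0$.

In case (A) take $\xi_*=(-h_0/M_{22},-1)$. By (\ref{eq:gamma}),
$$
\beta_0h_0+\langle W_0,\xi_*+\mathbf e_2\rangle=0,\qquad \gamma+h_0\mathbf e_1+B_0^T(\xi_*+\mathbf e_2)=h_0J\xi_* .
$$
The mean of $Q_t^{-1}$ is scalar, so $\Theta(t,\xi_*)=h_0\langle J\xi_*,Q_t^{-1}\xi_*\rangle$ has zero mean. Therefore
$$
W_0+B_0Q_t^{-1}\xi_*+h_0Q_t^{-1}J\xi_*=0\qquad\text{for all }t .
$$
Let $P_t$ be the traceless part of $Q_t^{-1}$. It anticommutes with $J$, and $P_t=R_{2t}P_0$. By Lemma \ref{L:shape}, $P_0$ is invertible. Subtracting the mean from the last identity gives $(B_0-h_0J)P_t\xi_*=0$ for all $t$. Since $\xi_*\ne0$, this forces $B_0=h_0J$, against $M_{11}>0$. The first assertion is proved.
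\medskip

\noindent\textbf{Step 5.} \emph{Proof of (\ref{eq:rigid}).} Fix the parameters. Let $\Omega_n\supset\{|q|<n\}$ and $C_n$ be as in (\ref{eq:harnack}). If (\ref{eq:rigid}) fails on every $\Omega_n$, there are fields $Y_n$, orthogonal to $\g$ in $L^2(U)$, with $\|Y_n\|_{\Omega_n}>(n+1)C_n[Y_n]_{\Omega_n}$. Then $\|Y_n\|_U>n[Y_n]_{\Omega_n}$. After normalization, Lemma \ref{L:compact} yields an expansive field outside $\g$, which is impossible.
\qed

\section{Locked configurations}\label{S:locked}

Consider a graph with vertices $1,\dots,n$ and at least one edge. A \emph{configuration} is a point $\q=(q_1,\dots,q_n)\in G^n$, taken modulo left translations, such that $\dd(q_i,q_j)$ is defined for every edge $ij$. Put
$$
\LL(\q)=\max_{ij\text{ edge}}\dd(q_i,q_j).
$$
A non-empty compact set $\K$ of configurations is \emph{locked at level $\ell_*$} if $\LL=\ell_*$ on $\K$ and $\LL>\ell_*$ on the rest of some neighbourhood of $\K$.

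\begin{Theorem}\label{T:locked}
Assume (\ref{eq:window}), and let $\ell$ be given by (\ref{eq:ell}). There are numbers $\ell_*$ arbitrarily close to $\ell$ for which some graph has a set $\K$ locked at level $\ell_*$, such that $q_1,\dots,q_n$ are distinct for every $\q\in\K$.
\end{Theorem}

\Proof
Let $\Omega$ be as in (\ref{eq:rigid}), and let $s>0$ be small. Up to a null set, divide $\Omega$ into non-empty open sets $\Omega_1,\dots,\Omega_n$ of diameter at most $s^2$, and choose $\bar q_i\in\Omega_i$. Join $i$ and $j$ if $\Omega_i\times\Omega_j$ contains a contact. By (\ref{eq:rigid}) there is at least one edge. Let $\mathcal B$ be the set of configurations with $q_1=\bar q_1$ and $\max_i|q_i-\bar q_i|\le s$. On $\mathcal B$ we have $\LL=\ell+O(s)$, and $\LL(\bar\q)\le\ell+Cs^2$.

Given $\q\in\mathcal B$, let $Y$ be the field equal to $\bar q_i-q_i$ on $\Omega_i$. For a contact $(q,q')\in\Omega_i\times\Omega_j$, Taylor's formula gives $\dd(q_i,q_j)=\ell-e_Y(q,q')+O(s^2)$. Hence $[Y]_\Omega\le(\LL(\q)-\ell)_++Cs^2$. Now $Y=0$ on $\Omega_1$, and $\|Z\|_\Omega\le C\inf_\Omega|Z|$ for $Z\in\g$. So (\ref{eq:rigid}) gives
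$$
\max_i|q_i-\bar q_i|\le C(\LL(\q)-\ell)_++Cs^2,
$$
with $C$ independent of $s$. For small $s$ it follows that $\LL>\LL(\bar\q)$ on $\partial\mathcal B$. Thus the set of minimizers of $\LL$ on $\mathcal B$ is locked, at a level $\ell_*=\ell+O(s)$.

Among all graphs which have a set $\K$ locked at this level, take one with the fewest vertices. Suppose that $q_i=q_j$ for some $\q\in\K$ and $i\ne j$. Then $ij$ is not an edge. The graph obtained by identifying $i$ and $j$ has the locked set $\K\cap\{q_i=q_j\}$, against minimality.
\qed

\section{The finite-dimensional reduction}\label{S:reduction}

Fix $\delta,\eps$, a graph, $\K$ and $\ell_*$ as in Theorem \ref{T:locked}, and fix $\alpha\in(0,1)$. From now on $\ell$ denotes a number slightly smaller than $\ell_*$, and $H=2/\ell$, $S=S_\ell$. All constants are independent of $\ell$. We first construct one neck, and then we attach the necks to the spheres.

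Let $\dd(q,q')$ be close to $\ell$. By strict convexity and the implicit function theorem, $qS$ and $q'S$ have a unique short common perpendicular, which depends smoothly on $q,q'$. Its signed length $d^0$ has the sign of $\dd(q,q')-\ell$ and is comparable with it. Take Fermi coordinates $(\xi,z)\in\R^2\times\R$ about this geodesic, centred at its midpoint, and set $\rho=|\xi|$. They are unique up to $O(2)$, and all that follows is equivariant. Near the origin the two spheres are graphs $\pm z=U^0_\pm(\xi)$.

Let $r>0$ be small. For small $\phi=(\phi_+,\phi_-)\in C^{2,\alpha}(\{\rho=r\})^2$, let $\mathcal D(\phi)$ be the pair of graphs $\pm z=U_\pm(\xi)$, $\rho\le r$, close to the spheres, with mean curvature $H$ and boundary values $U^0_\pm+\phi_\pm$. It depends smoothly on the \emph{data} $(q,q',\phi)$, and so does the signed length $d$ of its common perpendicular. For small $d>0$ define the small number $\tau$ by
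$$
d=2\tau\log(2/\tau),
$$
and put $\tau=0$ for $d\le0$. The derivative with respect to the data is denoted by $\mathsf D$.

\begin{Lemma}\label{L:neck}
Let $r$ be small. If $\phi$ and $d>0$ are small enough, there is an annulus $\mathcal A$ with mean curvature $H$, depending smoothly on the data, which near its boundary consists of two graphs $\pm z=U_\pm+v_\pm$, $\rho\le r$. The quantities
$$
\mathcal J=(v_\pm,\partial_\rho v_\pm)\big|_{\rho=r}\in(C^{2,\alpha}\times C^{1,\alpha})^2,\qquad
\mathcal N=\E(\mathcal A)-\E\big(\mathcal D(\phi+v|_{\rho=r})\big)
$$
satisfy
$$
\|\mathcal J\|\le C\tau,\qquad\|\mathsf D\mathcal J\|\le\frac C{|\log\tau|},\qquad \|\mathsf D\mathcal N\|\le C\tau,\qquad C^{-1}\tau d\le\mathcal N\le C\tau d .
$$
Hence $\mathcal J$ and $\mathcal N$, extended by zero for $d\le0$, are $C^1$ functions of the data.
\end{Lemma}

\Proof
With a cut-off we change coordinates in $\{\rho\le r/2\}$, where the discs are smooth, so that near the axis they become the Fermi coordinates of the common perpendicular of $\mathcal D(\phi)$. Then $U_\pm=d/2+u_\pm$, where $u_\pm$ is bounded in $C^{2,\alpha}$, and in $C^k$ near $0$, and vanishes to second order at $0$. The metric is bounded in $C^k$ and agrees with the Euclidean one up to $O(\rho^2)$. If $\phi$ is small in terms of $r$, these bounds do not depend on $r$. Neither do the constants in Estimates 1 and 2.

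Consider the catenoid $\xi=\rho e^{i\theta}$, $\rho=\tau\cosh s$, $z=\tau s$, truncated at $\rho=r$. Its halves are the graphs of $d/2+k$, where
$$
k=\tau\log\frac{\rho+\sqrt{\rho^2-\tau^2}}2 .
$$
Let $\nu=(-e^{i\theta}\sech s,\tanh s)$ be its Euclidean normal. Fix a rotationally symmetric field $\mathsf n(s,\theta)$ with $\langle\mathsf n,\nu\rangle>0$ and $\mathsf n=\pm\partial_z$ for $\pm s\ge1$. Fix also a cut-off $\chi(s)$, equal to $0$ for $|s|\le1$ and to $1$ for $|s|\ge2$. We displace the catenoid by $(\chi u_\pm+f)\,\mathsf n$, and we solve $\mathcal F(f):=\rho^2(\M-H)=0$.

A bound $O(\cdot)$ refers to H\"older norms on unit bands of the $(s,\theta)$-cylinder. We measure $f$ in $C^{2,\alpha}$ with the weight $\tau\rho$, and $\mathcal F$ in $C^{0,\alpha}$ with the weight
$$
\omega=\tau\rho\big((\tau/\rho)^{1/4}+\rho^{1/4}\big).
$$

\noindent\textbf{Estimate 1.} \emph{$\mathcal F(0)=O(\tau^2+\tau\rho^2)=O(\omega)$. For $f=O(\tau\rho)$, the linearization of $\mathcal F$ at $f$ differs by an operator with coefficients $O(\rho)$ from}
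$$
Lf=\tfrac12(\partial_s^2+\partial_\theta^2+2\sech^2s)\big(\langle\mathsf n,\nu\rangle f\big).
$$
Dilate a unit band by $1/\rho$. It becomes a piece of catenoid with bounded geometry, displaced by $O(\rho)$, in a metric which is Euclidean up to $O(\rho^2)$. This proves the second statement, and the first one for $|s|\le3$. For $|s|\ge2$ we have $\mathcal F(0)=\rho^2(\M[U_\pm+k]-\M[U_\pm])$, where the mean curvature of a graph has the form
$$
\M[U]=\big(a_0(\nabla U)+a_1(\xi,U,\nabla U)\big):\nabla^2U+b(\xi,U,\nabla U).
$$
Here $a_0$ is the Euclidean coefficient, which is even, and $a_0(\nabla k):\nabla^2k=0$. Moreover $a_1=O(\rho^2)$ and $b=O(\rho)$, together with their derivatives in $U$ and $\nabla U$. We have $\nabla U_\pm=O(\rho)$, $\nabla^2U_\pm=O(1)$, $k,\nabla k=O(\tau/\rho)$ and $\nabla^2k=O(\tau/\rho^2)$. So the difference of mean curvatures is bounded by a constant times
$$
\rho\Big(\rho+\frac\tau\rho\Big)\frac\tau{\rho^2}+\Big(\rho+\frac\tau\rho\Big)\frac\tau\rho=2\Big(\tau+\frac{\tau^2}{\rho^2}\Big).
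$$

\noindent\textbf{Estimate 2.} \emph{Require that the Fourier modes $0,\pm1$ of $f$ have zero Cauchy data at $s=0$, and that the other modes vanish at $\rho=r$. Then $L$ is invertible, with a bound independent of $\tau$ and $r$.}

For the low modes the homogeneous solutions are $\tanh s$, $1-s\tanh s$ and $\sech s$, $\sinh s+s\sech s$. The kernel of the Cauchy problem is therefore $O(e^{|s|-|\tilde s|})$ for $\tilde s$ between $0$ and $s$. A right-hand side $O(\omega)$ gives a solution bounded by $C\rho\int(\omega/\rho)\,ds\le C\tau\rho$. On the other modes $-\partial_\theta^2-2\sech^2s\ge2$, so the Dirichlet problem is solvable. Test the equation with the solution times $e^{-\frac83|s-s_0|}$. Since $(4/3)^2<2$ and $|\partial_s\log\omega|\le5/4<4/3$, the $L^2$ norm of the solution near $s_0$ is $O(\omega(s_0))$. Schauder estimates complete the argument.
\medskip

Since $\rho\cdot\tau\rho\le r^{1/4}\omega$, for small $r$ the map $f\mapsto f-L^{-1}\mathcal F(f)$ is a contraction of a ball of fixed radius. Its fixed point $f=O(\tau\rho)$ defines $\mathcal A$, and $v_\pm=k+f$. This gives the bound on $\mathcal J$.
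\medskip

\noindent\textbf{Estimate 3.} \emph{The derivative of $\mathcal J$.} Identify the cylinders for nearby $\tau$ by maps which preserve $\theta$, preserve $s$ for $|s|\le1$, and preserve $\rho$ for $|s|\ge3$. They respect the conditions of Estimate 2. Then $\mathcal F$ is smooth in $f$ and in the data, and so is the fixed point. A unit variation of the data changes the metric and $U_\pm$ at bounded speed, preserving their normalization along the axis, and it changes $\log\tau$ at speed $O(1/d)$. The function $\tau\partial_\tau k$ obeys the same bounds as $k$. So the computation of Estimate 1 can be differentiated. It gives $\mathsf D\mathcal F(0)=O(\omega/d)$, and shows that the coefficients of the linearization change at speed $O((\tau/\rho+\rho)/d)$. Hence $\mathsf D\mathcal F(f)=O(\omega/d)$ for fixed $f=O(\tau\rho)$. By Estimate 2 the derivative of the fixed point is $O(\tau\rho/d)$, and so $\|\mathsf D\mathcal J\|\le C\tau/d$.
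\medskip

\noindent\textbf{Estimate 4.} \emph{The energy.} Let $U^\sharp_\pm$ be the graphs which form $\mathcal D(\phi+v|_{\rho=r})$. The function $U_\pm^\sharp-U_\pm-k(r)$ has boundary values $O(\tau r)$, and it solves a uniformly elliptic linear equation with right-hand side $O(\tau|\log r|)$. So its gradient is $O(\tau)$, and
$$
\partial_\rho(U_\pm+v_\pm-U^\sharp_\pm)=\frac\tau r\big(1+O(r)\big)\quad\text{on }\{\rho=r\}.
$$
The two surfaces in the definition of $\mathcal N$ have mean curvature $H$ and the same boundary. The derivative of $\mathcal N$ is therefore the integral, over the boundary, of the difference of the conormals against the velocity of the boundary. This gives $\|\mathsf D\mathcal N\|\le C\tau$.

Now lower $\phi_+$ by a constant, at unit speed. Then $d$ decreases at a speed close to $1$. By Estimate 3 the upper boundary has velocity $-\partial_z+o(1)$ and the lower one has velocity $o(1)$. So $\mathcal N$ decreases at speed $2\pi\tau(1+O(r)+o(1))$. As $d\to0$, the area and volume of $\mathcal A$ tend to those of the discs, so $\mathcal N\to0$. Integration shows that $\mathcal N$ is comparable with $\tau d$.
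\qed

Let $\mathcal O$ be a small open neighbourhood of $\K$, with compact closure and $\LL>\ell_*$ on $\overline{\mathcal O}\setminus\K$. For small $\vartheta>0$ the set $\mathcal O_\vartheta=\{\q\in\mathcal O:\LL(\q)\le\ell_*+\vartheta\}$ is compact. For $\q\in\K$ the points $q_i$ are distinct. So two edges at $i$ with $\dd=\ell_*$ have different points of tangency on $q_iS_{\ell_*}$. By compactness we can choose $\varkappa>0$, $\mathcal O$ and $r$ so that, for $\q\in\mathcal O$, the discs $\{\rho\le2r\}$ of the edges with $\dd\ge\ell_*-2\varkappa$ are disjoint on each sphere $q_iS$. Call an edge \emph{active} if $\dd>\ell_*-\varkappa$.

For each $i$ choose a tubular neighbourhood of $q_iS$ and a smooth cut-off $\chi_i\ge0$, $\chi_i\not\equiv0$, on it. Over the discs $\{\rho\le\frac32r\}$ of the active edges we require that $\chi_i=0$, and that the graph of a function $f$ be given by $\pm z=U_\pm^0+f$. We make these choices smoothly in $\q$ and equivariantly under left translations.

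\begin{Theorem}\label{T:reduction}
Let $\vartheta$ be small, $\ell_*-\vartheta<\ell<\ell_*$ and $\q\in\mathcal O_\vartheta$. There are functions $f_i$ on $q_iS$ and fields $Z_i\in\g$, of class $C^1$ in $\q$, with the following properties.
\begin{itemize}
\item[(i)] The graph of $f_i$ has mean curvature $H+\chi_i\langle Z_i,N\rangle$ away from the circles $\{\rho=r\}$ of the active edges. Here $\langle Z_i,N\rangle$ is evaluated on $q_iS$.
\item[(ii)] If, for every active edge with $d>0$, the two discs are replaced by the annulus $\mathcal A$, one obtains a closed immersed surface $\Sigma(\q)$ of class $C^1$.
\item[(iii)] The largest value $\hat d$ of $d$ is comparable with $\LL(\q)-\ell>0$. If $\hat\tau$ is the corresponding neck size, then $f_i=O(\hat\tau)$, and $\partial_\q f_i=o(1)$ as $\vartheta\to0$, in the piecewise $C^{2,\alpha}$ norm.
\end{itemize}
\end{Theorem}

\Proof
We let $f_i$ be piecewise $C^{2,\alpha}$. Let $\mathbf j$ be the collection of the jumps, outer value minus inner value, of $(f_i,\partial_\rho f_i)$ across the circles. For prescribed $\mathbf j$ we solve the equation in (i), together with
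$$
\int_{q_iS}\chi_if_i\langle Z,N\rangle=0\qquad\text{for all }Z\in\g .
$$
For $\mathbf j=0$ a solution is $f_i=0$, $Z_i=0$. A Jacobi function cannot vanish on an open set. So, by Lemma \ref{L:spheres}, the functions $\chi_i\langle Z,N\rangle$ span a complement of the range of the Jacobi operator, and the integral conditions remove the kernel. Thus the linearized transmission problem is invertible. We obtain a solution which is smooth in $(\q,\mathbf j)$ and is $O(\|\mathbf j\|)$, together with its derivative in $\q$.

For an active edge, let $\phi(\q,\mathbf j)$ be the inner boundary values of the two functions involved. Their graphs over $\{\rho\le r\}$ form $\mathcal D(\phi)$, and $d=d^0+O(\|\mathbf j\|)$. Property (ii) amounts to the equation
$$
\mathbf j=\mathcal J\big(\q,\phi(\q,\mathbf j)\big),
$$
where $\mathcal J$ now collects all active edges. For $\|\mathbf j\|\le\vartheta$ we have $d\le C\vartheta$. By Lemma \ref{L:neck} the right-hand side is then $O(\vartheta/|\log\vartheta|)$, with derivatives $O(1/|\log\vartheta|)$. The contraction principle gives a unique solution $\mathbf j(\q)$, of class $C^1$, with $\|\mathbf j\|\le C\hat\tau$ and $\partial_\q\mathbf j=o(1)$. An edge with $\dd\le\ell_*-\varkappa/2$ has $d<0$ and zero jump. So the solution is not affected when such an edge enters or leaves the active set, and it is $C^1$ on all of $\mathcal O_\vartheta$. Finally $\hat d=\max d^0+O(\hat\tau)$, where $\max d^0$ is positive and comparable with $\LL(\q)-\ell$. Hence $\hat d>0$, and (iii) follows from $\hat\tau=o(\hat d)$.
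\qed

\section{Minimization and Alexandrov embeddedness}\label{S:variational}

It remains to choose $\q$ so that the multipliers $Z_i$ vanish, and to examine the resulting surface.

\begin{Theorem}\label{T:cmc}
For every $\ell<\ell_*$ close enough to $\ell_*$ there is $\q\in\mathcal O_\vartheta$ such that $\Sigma(\q)$ is a smooth, Alexandrov embedded surface with constant mean curvature $2/\ell$.
\end{Theorem}

\Proof
Fix $\vartheta$ small and set $E(\q)=\E(\Sigma(\q))-n\,\E(S)$.
\medskip

\noindent\textbf{Step 1.} \emph{$E$ has an interior minimum.} Replace each annulus in $\Sigma(\q)$ by the pair of discs $\mathcal D(\phi+v|_{\rho=r})$ with the same boundary. We obtain $n$ graphs over the spheres $q_iS$, with Lipschitz norm $O(\hat\tau)$. The spheres are critical points of $\E$, and therefore
$$
E(\q)=\sum_{\text{active edges}}\mathcal N+O(\hat\tau^2).
$$
By Lemma \ref{L:neck} this decomposition also shows that $E$ is of class $C^1$. Since $\hat\tau=o(\hat d)$, the energy $E$ is comparable with $\hat\tau\hat d$, and hence with
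$$
\frac{(\LL(\q)-\ell)^2}{|\log(\LL(\q)-\ell)|}.
$$
As $\ell\to\ell_*$ this tends to zero on $\K$, and it stays bounded away from zero on $\{\LL=\ell_*+\vartheta\}$. So the minimum of $E$ over $\mathcal O_\vartheta$ is attained at an interior point $\q$.
\medskip

\noindent\textbf{Step 2.} \emph{At this point all $Z_i$ vanish.} Move each $q_i$ along the flow of $Z_i$. For an active edge, the derivative of the energy of the annulus, or of the pair of discs, is a boundary term. This holds also when $d=0$, because there $\mathsf D\mathcal J=\mathsf D\mathcal N=0$. These terms cancel the boundary terms of the outer parts, since $\Sigma(\q)$ is $C^1$. By Theorem \ref{T:reduction} (iii), the normal velocity on the support of $\chi_i$ is $\langle Z_i,N\rangle+o(1)\max_k|Z_k|$, where $|Z_k|$ is the length of $Z_k$ at $q_k$. So (\ref{eq:first}) gives
$$
0=\sum_i\int_{q_iS}\chi_i\langle Z_i,N\rangle^2+o(1)\max_k|Z_k|^2 .
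$$
For small $\vartheta$ this forces $Z_i=0$ for all $i$. Thus $\Sigma(\q)$ is $C^1$ and piecewise $C^{2,\alpha}$, with mean curvature $H$. By elliptic regularity it is smooth.
\medskip

\noindent\textbf{Step 3.} \emph{$\Sigma(\q)$ is Alexandrov embedded.} Cut each annulus along $\{s=0\}$, and span this curve by an almost flat disc. Each half of the annulus is a graph over $\{\tau\cosh1\le\rho\le r\}$ for $|s|\ge1$. After dilation by $1/\tau$, its part $|s|\le2$ is $C^1$-close to the corresponding part of the standard catenoid. Hence the $i$-th graph, completed by its half annuli and by the spanning discs, is an embedded piecewise smooth sphere. It bounds a ball into which $N$ points. The two balls adjacent to a spanning disc lie, near that disc, on opposite sides of it. Gluing the $n$ balls abstractly along these discs, we obtain a compact three-manifold immersed in $X_{\delta,\eps}$ whose mean convex boundary is $\Sigma(\q)$.
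\qed

\noindent\emph{Proof of Theorem \ref{T:main}.}
Let $\delta_0$ and $\eps_0$ be given by Lemma \ref{L:shape} and Theorem \ref{T:rigid}, and put
$$
I_{\delta,\eps}=\big\{2/\Phi(0,\pi+\eta):\ \eps^{3/2}<\eta<2\eps^{3/2}\big\}.
$$
By Theorems \ref{T:locked} and \ref{T:cmc}, every point of this interval is a limit of open intervals of values $H$ for which the CMC surface $\Sigma(\q)$ exists. Since $\hat d>0$, some component of $\Sigma(\q)$ contains a neck. This component is Alexandrov embedded. Its area is close to $k$ times the area of $S$, for an integer $k\ge2$. By \cite[Theorem 1.1]{MMPR}, two immersed spheres with the same constant mean curvature in a homogeneous three-manifold differ by an ambient isometry. So the component is not a sphere. Being closed and oriented, it has positive genus.
\qed

\end{document}
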